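\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Ind}{\mathbb{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[The Cubic Schr\"odinger Equation on $S^2\times S^1$]{The Cubic Schr\"odinger Equation on $S^2\times S^1$\\ at the Critical Regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35Q55; Secondary 42B37, 58J40.}
\keywords{Nonlinear Schr\"odinger Equation, Bilinear Strichartz Estimates, Endpoint Estimates, Spherical Harmonics, Exponential Sums}

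\begin{abstract}
Consider the cubic nonlinear Schr\"odinger equation on the product of the unit two-sphere and the unit circle. We prove that the Cauchy problem is locally well-posed in $H^s$ for every $s\geq 1/2$. This is the exponent dictated by scaling, and there is no smooth flow below it. The range previously known, due to Burq, G\'erard and Tzvetkov, was $s>3/4$. The same result holds whenever the square of the radius of the sphere is rational, and for arbitrary radii we obtain the range $s>1/2$. Our main tool is a scale-invariant bilinear Strichartz estimate. To prove it, we show that products of spherical harmonics obey an approximate conservation law for the degree, and we bound the resulting sums over lattice points without the loss that usually comes from the divisor function.
\end{abstract}
\maketitle

\section{Introduction}

Consider the \emph{cubic nonlinear Schr\"odinger equation}
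\begin{equation}\label{NLS}
 i\partial_t u+\Delta u=\pm|u|^2u,\qquad u(0)=\phi,
\end{equation}
on a compact Riemannian manifold of dimension three. Euclidean scaling singles out $H^{1/2}$ as the largest Sobolev space in which one can hope to solve \eqref{NLS} by iteration. Whether this exponent is reached depends on the geodesic flow and on the arithmetic of the spectrum. In this paper we study the product
\[
 X=S^2_\rho\times S^1
\]
of the round sphere of radius $\rho$ and the unit circle. This manifold has eigenfunctions which concentrate strongly, as on a sphere, and also a dense set of eigenvalues, as on a torus. Estimating the two effects separately gives well-posedness for $s>3/4$, a result of Burq, G\'erard and Tzvetkov from 2005 \cite{BGTb}. We show that the two effects cannot be extremal at the same time, and that the true threshold is $1/2$.

\subsection{Statement of Main Results}

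Solutions are constructed in a Banach space $Y^s_T\subset C([0,T];H^s(X))$ of a standard kind, defined in the appendix.

\begin{theorem}\label{thm:lwp}
Suppose that $\rho^2$ is rational and $s\geq 1/2$, or that $\rho>0$ is arbitrary and $s>1/2$. Then every element of $H^s(X)$ has a neighborhood $\mathcal U$, with an associated time $T>0$, such that for each $\phi\in\mathcal U$ the equation \eqref{NLS} has a unique solution $u\in Y^s_T$. The map $\phi\mapsto u$ is Lipschitz and smooth on $\mathcal U$. If $s>1/2$, then $\mathcal U$ can be taken to be any ball in $H^s(X)$.
\end{theorem}

Let $P_N$, for $N\in\{1,2,4,\dots\}$, be the projection onto frequencies of size $N$; see Section \ref{sec:setup} for the precise definition.

\begin{remark}\label{rem:sharp}
The exponent $1/2$ cannot be lowered, for the following familiar reason. If the map $\phi\mapsto u(T)$ is of class $C^3$ near the origin of $H^s$, then its cubic term is bounded, so that $v=e^{it\Delta}\phi$ satisfies
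\[
 \Big\|\int_0^Te^{-it\Delta}(|v|^2v)\,dt\Big\|_{H^s}\lesssim\|\phi\|_{H^s}^3 .
\]
If $\phi=P_N\phi$, pairing with $\phi$ gives $\|v\|_{L^4([0,T]\times X)}^4\lesssim N^{2s}\|\phi\|_2^4$. Now let $\phi$ be the kernel of $P_N$ at a point $z_0$, normalized in $L^2$. Then $|v(t,z_0)|\gtrsim N^{3/2}$ for $|t|\ll N^{-2}$, and Bernstein's inequality gives $\|v\|_4^4\gtrsim N$. Thus $s\geq1/2$.
\end{remark}

\begin{remark}
The case $s=1/2$ with $\rho^2$ irrational is not covered. Our endpoint argument uses congruences between eigenvalues.
\end{remark}

Theorem \ref{thm:lwp} is a consequence of the following estimate for the linear equation.

\begin{theorem}\label{thm:bil}
Let $N_1\geq N_2$, and suppose $f=P_{N_1}f$ and $g=P_{N_2}g$. If $\rho^2$ is rational, then with $\delta=1/384$,
\begin{equation}\label{bilcrit}
 \|e^{it\Delta}f\cdot e^{it\Delta}g\|_{L^2([0,1]\times X)}\lesssim N_2^{1/2}\Big(\frac{N_2}{N_1}+\frac1{N_2}\Big)^{\delta}\|f\|_2\|g\|_2 .
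\end{equation}
For every $\rho>0$ and $\varepsilon>0$, the left side of \eqref{bilcrit} is $\lesssim_\varepsilon N_2^{1/2+\varepsilon}\|f\|_2\|g\|_2$.
\end{theorem}

The passage from bilinear estimates to well-posedness follows \cite{HHK,HTT,Herr}. We prove the version we need in the appendix.

\begin{prop}\label{prop:fixed}
Let $1/2\leq\sigma\leq1$ and $\delta>0$, and suppose \eqref{bilcrit} holds with $N_2^\sigma$ in place of $N_2^{1/2}$. Then the conclusions of Theorem \ref{thm:lwp} hold for all $s\geq\sigma$, where $\mathcal U$ can be any ball when $s>\sigma$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:lwp}]
If $\rho^2$ is rational, apply Proposition \ref{prop:fixed} with $\sigma=1/2$. In general, given $s>1/2$, choose $\varepsilon>0$ so that $\sigma=1/2+2\varepsilon<\min(s,1)$. Since $N_2^{1/2+\varepsilon}=N_2^\sigma N_2^{-\varepsilon}$, the second part of Theorem \ref{thm:bil} gives the hypothesis of Proposition \ref{prop:fixed} with $\delta=\varepsilon$.
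\end{proof}

\subsection{A Resulting Strichartz Estimate}

Theorem \ref{thm:bil} also gives the $L^4$ estimate with the same number of derivatives as on $\RR^3$. By Remark \ref{rem:sharp}, this number is optimal.

\begin{corollary}
If $\rho^2$ is rational, then $\|e^{it\Delta}f\|_{L^4([0,1]\times X)}\lesssim\|f\|_{H^{1/4}(X)}$.
\end{corollary}

\begin{proof}
Put $\alpha_N=N^{1/4}\|P_Nf\|_2$. By \eqref{bilcrit} and Schur's test,
\[
 \|(e^{it\Delta}f)^2\|_2\lesssim\sum\nolimits_{N_2\leq N_1}(N_2/N_1)^{1/4}\alpha_{N_1}\alpha_{N_2}\lesssim\sum\nolimits_N\alpha_N^2.\qedhere
\]
\end{proof}

\subsection{Related Results}

On an arbitrary compact three-manifold, the Strichartz estimates of \cite{BGT04} give well-posedness of \eqref{NLS} for $s>1$. On the three-dimensional torus, Bourgain \cite{B93} reached $s>1/2$. The endpoint on tori follows from the decoupling theorem of Bourgain and Demeter \cite{BD}, the scale-invariant estimates of Killip and Vi\c san \cite{KV}, and the method of Herr, Tataru and Tzvetkov \cite{HTT}.

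Burq, G\'erard and Tzvetkov \cite{BGTa,BGTb} treated spheres and $S^2\times S^1$ by combining multilinear estimates for eigenfunctions with lattice point counts. In the bilinear estimate on $S^2\times S^1$, the first step costs $N_2^{1/4}$ and the second costs $N_2^{1/2+\varepsilon}$, which explains the exponent $3/4$. For the quintic equation this approach loses no power, and Herr and Strunk \cite{HS} refined it to reach the critical space $H^1(S^2\times S^1)$. Zhang \cite{Zhang} extended these methods to general products of spheres and tori. His table of known results has $s>3/4$ for the cubic equation on $S^2\times S^1$, and he points to products with a two-sphere factor as a case that is not well understood. We know of no later improvement.

Our treatment of the sphere is closest to the work of Huang and Sogge \cite{HuangSogge}. They proved space-time estimates on Zoll manifolds, sharp up to $\varepsilon$, by separating waves according to the angle between them and comparing nearly parallel waves with solutions on a circle. We use the same principle, implemented through the Clebsch--Gordan decomposition. Representation theory was used to prove bilinear eigenfunction estimates on $S^3$ by Deng, Zhang and Zhao \cite{DZZ}.

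Two natural routes to the endpoint are not available. The $L^4$ estimate on the two-dimensional torus has an unavoidable logarithmic loss, whose exact size was found by Herr and Kwak \cite{HK}. Also, the method of \cite{HTT} would call for a scale-invariant estimate in $L^p$ with $p<4$, and on $X$ this leads to an exponential sum estimate of the kind conjectured in \cite{Zhang}. We work at $p=4$ throughout. Sorting frequency differences by their greatest common divisor, as we do in Section \ref{sec:windows}, also plays a role in \cite{HK}. Decompositions into residue classes were used to prove lossless subcritical estimates on tori in \cite{DFGGL,Yang}.

\subsection{Summary of Proof}

A frequency on $X$ is a pair $(k,m)$, where $k$ is the degree of a spherical harmonic and $m$ is a frequency on the circle. In an interaction of four waves, $m$ is conserved exactly but $k$ is not. We sort interactions by the size $M$ of the error allowed in the conservation of $k$, where $1\leq M\lesssim N=N_2$. Section \ref{sec:setup} deduces Theorem \ref{thm:bil} from three estimates.
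\begin{itemize}
\item[(A)] Interactions with error $M$ have strength $O((N/M)^{1/2})$. This is proved in Section \ref{sec:sphere}. Together with the $L^4$ estimate on the torus, it already gives the range $s>1/2$.
\item[(B)] If the conservation of $k$ is ignored altogether, the sum over interactions is $O(N)$ with no loss, and it is smaller for frequencies in a thin product of arithmetic progressions. This is proved in Section \ref{sec:trace} by a large values argument.
\item[(C)] The sum over interactions with error at most $M$ is $O(M^{3/4}N^{1/4})$. This is proved in Section \ref{sec:windows}. We count lattice points in residue classes, and use (B) to discard the frequencies at which the count is abnormally large.
\end{itemize}
The bounds in (A) and (C) multiply to $N(M/N)^{1/4}$, which can be summed over dyadic $M$.

\section{Preliminary Setup}\label{sec:setup}

Implicit constants may depend on $\rho$. Spheres and circles carry their invariant probability measures. We write $\TT=\RR/\ZZ$ and $e(x)=e^{2\pi ix}$, and use the maximum norm on $\ZZ^2$. The number of divisors of $q$ is $\tau(q)$, and the number of its prime divisors is $\omega(q)$. Recall that $\tau(q)\lesssim_\varepsilon q^\varepsilon$, and hence $C^{\omega(q)}\lesssim_{C,\varepsilon}q^\varepsilon$.

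Let $\HH_k$ be the space of spherical harmonics of degree $k$ on $S^2$, and let $\Pi_k$ be the orthogonal projection onto it. Put $\Ind=\NN_0\times\ZZ$, and write its elements as $a=(k,m)=(k_a,m_a)$. Every $f\in L^2(X)$ has an expansion
\[
 f(x,y)=\sum\nolimits_{a\in\Ind}f_a(x)e^{im_ay},\qquad f_a\in\HH_{k_a}.
\]
The operator $P_N$ keeps the terms with $N\leq1+|a|<2N$, and we use the norm $\|f\|_{H^s}^2=\sum_NN^{2s}\|P_Nf\|_2^2$. The eigenvalues of $-\Delta$ are $\rho^{-2}k(k+1)+m^2$. A linear change of the time variable only affects the constants in Theorem \ref{thm:bil}, so we may take the eigenvalues to be
\[
 \lambda_a=Ak(k+1)+Bm^2,\qquad A,B>0,
\]
where $A$ and $B$ are integers if $\rho^2$ is rational. We call this the \emph{integral case}.

For a finitely supported $c:\Ind\to[0,\infty)$, define a function on $\ZZ^3$ by
\begin{equation}\label{defGamma}
 \Gamma_c(h,j,n)=\sum\big\{c_ac_{a'}:\ a-a'=(h,j),\ \lfloor\lambda_a\rfloor-\lfloor\lambda_{a'}\rfloor=n\big\}.
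\end{equation}
In the integral case, the pairs $a=(k,m)$, $a'=(k',m')$ in this sum satisfy
\begin{equation}\label{nformula}
 n=Ah(k+k'+1)+Bj(m+m').
\end{equation}
For dyadic $M\geq1$, a \emph{window of length $M$} is an interval $J=[pM,(p+1)M)$ with $p\in\ZZ$. For $\Gamma:\ZZ^3\to[0,\infty)$ put
\[
 [\Gamma]_M^2=\sum_{|J|=M}\sum_{j,n}\Big(\sum_{h\in J}\Gamma(h,j,n)\Big)^2,\qquad
 [\Gamma]_\infty^2=\sum_{j,n}\Big(\sum_{h\in\ZZ}\Gamma(h,j,n)\Big)^2 .
\]
These quantities are increasing in $\Gamma$, obey the triangle inequality, and satisfy
\begin{equation}\label{trivial}
 [\Gamma]_M\leq[\Gamma]_\infty,\qquad[\Gamma]_M\leq M^{1/2}[\Gamma]_1 .
\end{equation}

We will often localize $c$, as follows. Given integers $R_1,R_2\geq1$, consider the rectangles $Q=[p_1R_1,(p_1+2)R_1)\times[p_2R_2,(p_2+2)R_2)$ with $p_1,p_2\in\ZZ$. Each point lies in four of them, and two points whose coordinates differ by at most $R_1$ and $R_2$ lie in a common one. Therefore
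\begin{equation}\label{localize}
 \Gamma_c\one_{\{|h|\leq R_1,\,|j|\leq R_2\}}\leq\sum\nolimits_Q\Gamma_{c\one_Q},\qquad\sum\nolimits_Q\|c\one_Q\|_2^2=4\|c\|_2^2 .
\end{equation}

\begin{lemma}\label{lem:lossy}
If $c$ is supported in a square of side $R\geq1$, then $[\Gamma_c]_1\lesssim_\varepsilon R^\varepsilon\|c\|_2^2$.
\end{lemma}

\begin{proof}
The Fourier transform of $(1-|t|)_+$ is non-negative, and is at least $1/2$ on $[-2,2]$. Expanding the fourth power, we obtain
\[
 [\Gamma_c]_1^2\leq2\int_{-1}^1\int_{\TT^2}\Big|\sum\nolimits_ac_a\,e(kx+my)e^{-it\lambda_a}\Big|^4dx\,dy\,dt .
\]
A Galilean change of variables removes the linear term of $\lambda_a$ and moves the square to the origin. The right side is then $O_\varepsilon(R^\varepsilon\|c\|_2^4)$ by the $L^4$ Strichartz estimate on rectangular two-dimensional tori, proved in \cite{B93} for the square torus and in \cite[Theorem 2.4]{BD} in general.
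\end{proof}

We now state the estimates (A), (B) and (C). For a large constant $C_1=C_1(A,B)$, let
\[
 \Omega_N=\{(h,j,n):|(h,j)|\leq4N,\ |n|\leq C_1N^2\}.
\]

\begin{prop}\label{prop:transfer}
Let $f=P_{N_1}f$ and $g=P_Ng$, and put $c_a=\|f_a\|_2$ and $b_a=\|g_a\|_2$. Then
\[
 \|e^{it\Delta}f\cdot e^{it\Delta}g\|_{L^2([0,1]\times X)}\lesssim\sum_{M\leq2N}(N/M)^{1/4}\,[\Gamma_c\one_{\Omega_N}]_M^{1/2}\,[\Gamma_b\one_{\Omega_N}]_M^{1/2}.
\]
\end{prop}

In the integral case, define $F_c(t,y)=\sum_ac_a\,e(\lambda_at+m_ay)$ on $\TT^2$. The pairs $(\lambda_a,m_a)$ are distinct, so $\|F_c\|_2=\|c\|_2$. For $c\geq0$, Parseval's identity gives
\begin{equation}\label{parseval}
 [\Gamma_c]_\infty=\|F_c\|_{L^4(\TT^2)}^2 .
\end{equation}

\begin{prop}\label{prop:trace}
Assume the integral case. Let $N\geq1$ be an integer, and let $I_1\subset\NN_0$ and $I_2\subset\ZZ$ be arithmetic progressions with at most $N$ terms each. Then for every complex sequence $c$ supported in $I_1\times I_2$,
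\[
 \|F_c\|_{L^4(\TT^2)}^4\lesssim N\Big(\frac{\#I_1\,\#I_2}{N^2}\Big)^{1/24}\|c\|_2^4 .
\]
The constant does not depend on the first terms or the common differences of $I_1$ and $I_2$.
\end{prop}

\begin{prop}\label{prop:window}
Assume the integral case. For all dyadic $M$ and $N$, and all finitely supported $c\geq0$,
\[
 [\Gamma_c\one_{\{|(h,j)|\leq N\}}]_M\lesssim M^{3/8}N^{1/8}\|c\|_2^2 .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:bil}]
Write $N=N_2$, normalize $\|f\|_2=\|g\|_2=1$, and let $c$ and $b$ be as in Proposition \ref{prop:transfer}. By \eqref{trivial}, \eqref{localize} and Lemma \ref{lem:lossy}, both $[\Gamma_c\one_{\Omega_N}]_M$ and $[\Gamma_b\one_{\Omega_N}]_M$ are $O_\varepsilon(M^{1/2}N^\varepsilon)$. Proposition \ref{prop:transfer} then gives the second assertion of the theorem.

Now assume the integral case, and put $\kappa=N/N_1+1/N$. We claim that
\begin{equation}\label{gain}
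 [\Gamma_c\one_{\Omega_N}]_\infty\lesssim N^{1/2}\kappa^{1/96}\|c\|_2^2 .
\end{equation}
By \eqref{localize}, it suffices to prove this when $c$ is also supported in a square of side $8N$. If $N_1\leq4N$, it follows from \eqref{parseval} and Proposition \ref{prop:trace}. Suppose $N_1>4N$, and fix a point $(k_0,m_0)$ in the support of $c$. By \eqref{nformula}, on the support of $\Gamma_c\one_{\Omega_N}$ we have
\begin{equation}\label{strip}
 |Ak_0h+Bm_0j|\lesssim N^2 .
\end{equation}
Choose a dyadic $H\sim1+N(N/N_1)^{1/2}$, so that $H/N\lesssim\kappa^{1/2}$. There are two cases.
\begin{itemize}
\item Suppose $k_0\geq(NN_1)^{1/2}$. For each $j$, the inequality \eqref{strip} confines $h$ to $O(1)$ windows of length $H$. By Proposition \ref{prop:window},
\[
 [\Gamma_c\one_{\Omega_N}]_\infty\lesssim[\Gamma_c\one_{\Omega_N}]_H\lesssim N^{1/2}(H/N)^{3/8}\|c\|_2^2 .
\]
\item Suppose $k_0<(NN_1)^{1/2}$. Then $|m_0|\geq N_1/2$, and \eqref{strip} gives $|j|\lesssim H$. Use \eqref{localize} to pass to rectangles with sides $O(N)$ and $O(H)$. By \eqref{parseval} and Proposition \ref{prop:trace},
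\[
 [\Gamma_c\one_{\Omega_N}]_\infty\lesssim N^{1/2}(H/N)^{1/48}\|c\|_2^2 .
\]
\end{itemize}
This proves \eqref{gain}. The geometric mean of \eqref{gain} and the bound of Proposition \ref{prop:window} gives
\[
 [\Gamma_c\one_{\Omega_N}]_M\lesssim N^{1/2}(M/N)^{3/16}\kappa^{1/192},\qquad\text{while}\qquad[\Gamma_b\one_{\Omega_N}]_M\lesssim N^{1/2}(M/N)^{3/8}.
\]
The sum in Proposition \ref{prop:transfer} is therefore
\[
 \lesssim N^{1/2}\kappa^{1/384}\sum\nolimits_{M\leq2N}(M/N)^{1/32}\lesssim N^{1/2}\kappa^{1/384}.\qedhere
\]
\end{proof}

\section{Quasi-Orthogonality For Products of Spherical Harmonics}\label{sec:sphere}

In this section we prove Proposition \ref{prop:transfer}. The product of harmonics of degrees $k$ and $l$ has components of degree $L$ only for $|k-l|\leq L\leq k+l$. For such $L$, define the \emph{defect}
\[
 D(k,l,L)=\min\big(k+l-L,\ L-|k-l|\big)\in[0,\min(k,l)].
\]
A small defect corresponds to two waves travelling along nearly the same great circle. The first lemma says that components with a large defect are small.

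\begin{lemma}\label{lem:product}
Let $f\in\HH_k$ and $g\in\HH_l$. Let $\mathcal L$ be a set of integers in $[|k-l|,k+l]$ such that $L\geq k/2$ and $1+D(k,l,L)\geq M$ for every $L\in\mathcal L$. Then
\[
 \sum\nolimits_{L\in\mathcal L}\|\Pi_L(fg)\|_2^2\lesssim\Big(\frac{1+l}{M}\Big)^{1/2}\|f\|_2^2\|g\|_2^2 .
\]
\end{lemma}

\begin{proof}
As a representation of $SO(3)$, the space $\HH_k\otimes\HH_l$ is an orthogonal sum of subspaces $\mathcal W_L\cong\HH_L$, one for each $L$ with $|k-l|\leq L\leq k+l$. Pointwise multiplication commutes with rotations. By Schur's lemma it maps $\mathcal W_L$ into $\HH_L$, and multiplies squared norms there by a constant $\gamma_L\geq0$. The sum in the lemma is thus at most $\max_{\mathcal L}\gamma_L\cdot\|f\otimes g\|^2$.

The kernel of $\Pi_k$ is $(2k+1)\mathsf p_k(x\cdot x')$, where $\mathsf p_k$ is the Legendre polynomial. The squared Hilbert--Schmidt norm of $f\otimes g\mapsto\Pi_L(fg)$ equals $(2L+1)\gamma_L$, and it also equals the integral of the product of the kernels of $\Pi_k$, $\Pi_l$ and $\Pi_L$. Hence
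\[
 \gamma_L=(2k+1)(2l+1)\cdot\frac12\int_{-1}^1\mathsf p_k\mathsf p_l\mathsf p_L .
\]
The integral vanishes if $k+l+L$ is odd. If $k+l+L=2w$ is even, then Adams' formula \cite{Adams} states that
\[
 \frac12\int_{-1}^1\mathsf p_k\mathsf p_l\mathsf p_L=\frac1{2w+1}\,\frac{\beta_{w-k}\beta_{w-l}\beta_{w-L}}{\beta_w},\qquad\beta_n=4^{-n}\binom{2n}n\sim(1+n)^{-1/2}.
\]
With $k_+=\max(k,l)$ and $k_-=\min(k,l)$, we conclude that
\[
 \gamma_L\lesssim\frac{(1+k_+)(1+k_-)}{\big[(1+w)(1+w-k_-)(1+w-k_+)(1+w-L)\big]^{1/2}} .
\]
For $L\in\mathcal L$ we have $L\geq\max(k/2,l-k)\geq(k+l)/5$. So $w\geq w-k_-\geq L/2\geq k_+/10$. The numbers $w-k_+$ and $w-L$ have sum $k_-$, and the smaller of them is $D(k,l,L)/2$. It follows that $\gamma_L\lesssim((1+k_-)/M)^{1/2}$.
\end{proof}

The condition $L\geq k/2$ excludes waves of nearly equal degree travelling in opposite directions. We arrange it by means of the next lemma. For a unit vector $\nu\in\RR^3$, let $\mathsf L_\nu$ be the self-adjoint generator of the rotations about $\nu$. Its eigenvalues on $\HH_k$ are the integers from $-k$ to $k$. We say that a function has \emph{order at least $\mu$ about $\nu$} if it is a sum of eigenfunctions of $\mathsf L_\nu$ with eigenvalues at least $\mu$.

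\begin{lemma}\label{lem:axes}
Every $f\in\HH_k$ is a sum of six functions $f^\nu\in\HH_k$, indexed by $\nu\in\{\pm e_1,\pm e_2,\pm e_3\}$, such that $f^\nu$ has order at least $k/2$ about $\nu$ and $\|f^\nu\|_2\leq4\|f\|_2$.
\end{lemma}

\begin{proof}
We may assume $k\geq1$. Let $\mathsf E_i$ be the spectral projection of $\mathsf L_{e_i}$ on $\HH_k$ for the set $\{|\mu|\geq k/2\}$, and let $\mathsf S=\mathsf E_1+\mathsf E_2+\mathsf E_3$. As operators on $\HH_k$,
\[
 k(k+1)=\sum\nolimits_i\mathsf L_{e_i}^2\leq\tfrac34k^2+k^2\mathsf S .
\]
Thus $\mathsf S\geq1/4$. Write $f=\sum_i\mathsf E_i\mathsf S^{-1}f$, and split each term according to the sign of $\mu$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:transfer}]
By Lemma \ref{lem:axes}, we may assume that each $f_a$ has order at least $k_a/2$ about one fixed $\nu$, with $\|f_a\|_2\leq4c_a$. Split $g$ into the parts on which $\mathsf L_\nu$ is non-negative and negative. For the second part, replace $e^{it\Delta}g$ by its complex conjugate; this does not change the norm of the product, and it reverses the sign of $\mathsf L_\nu$. It then suffices to bound
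\[
 G=\sum\nolimits_{a,z\in\Ind}f_a(x)g_z(x)\,e^{i(m_a+\varsigma m_z)y}e^{-i(\lambda_a+\varsigma\lambda_z)t},
\]
where $\varsigma\in\{1,-1\}$ is fixed, and $g_z\in\HH_{k_z}$ has order at least $0$ about $\nu$ and norm at most $b_z$.

The product $f_ag_z$ has order at least $k_a/2$, so $\Pi_L(f_ag_z)=0$ for $L<k_a/2$. The defect $D(k,l,L)$ equals one of
\[
 k+l-L,\qquad L-k+l,\qquad L+k-l,
\]
and we define the \emph{type} of $(k,l,L)$ to be the first of these expressions which equals it. For a type $\theta$ and a dyadic $M\leq2N$, let $G_{a,z}^{\theta,M}$ be the sum of $\Pi_L(f_ag_z)$ over those $L\geq k_a/2$ for which $(k_a,k_z,L)$ has type $\theta$ and $M\leq1+D(k_a,k_z,L)<2M$. This gives a decomposition $G=\sum_{\theta,M}G^{\theta,M}$. By Lemma \ref{lem:product},
\[
 \|G^{\theta,M}_{a,z}\|_{L^2(S^2)}\lesssim(N/M)^{1/4}c_ab_z .
\]
The functions $G^{\theta,M}_{a,z}$ and $G^{\theta,M}_{a',z'}$ are orthogonal unless they share a value of $L$. If they do, subtracting the two defects gives
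\[
 |(k_a-k_{a'})\pm(k_z-k_{z'})|<M
\]
for a sign determined by $\theta$.

Choose a Schwartz function $\chi\geq0$ with $\chi\geq1$ on $[0,1]$ and with Fourier transform supported in $[-1,1]$, and expand $\int\chi(t)\|G^{\theta,M}(t)\|_{L^2(X)}^2dt$. The integrals in $y$ and $t$ leave only the terms with
\[
 m_a-m_{a'}=\varsigma(m_{z'}-m_z),\qquad|\lambda_a-\lambda_{a'}-\varsigma(\lambda_{z'}-\lambda_z)|\leq1 .
\]
Consequently
\[
 \|G^{\theta,M}\|_{L^2([0,1]\times X)}^2\lesssim\Big(\frac NM\Big)^{1/2}\sum_\pm\sum_j\sum_{|n-n'|\leq3}\ \sum_{|h\pm h'|<M}\Gamma_c(h,j,n)\,\Gamma_b(h',j,n').
\]
On the support of $\Gamma_b$ we have $|h'|<2N$, $|j|<4N$ and $|n'|\lesssim N^2$. Both factors may therefore be restricted to $\Omega_N$. Each window of length $M$ for $h$ is paired with $O(1)$ windows for $h'$, and conversely. By Cauchy--Schwarz, the right side is $\lesssim(N/M)^{1/2}[\Gamma_c\one_{\Omega_N}]_M[\Gamma_b\one_{\Omega_N}]_M$. Take square roots, and sum over $\theta$ and $M$.
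\end{proof}

\section{Analysis of the Longest Window via Large Values}\label{sec:trace}

In this section we prove Proposition \ref{prop:trace}. Values of $|F_c|^2$ up to a constant multiple of $N$ are controlled by Parseval's identity. Larger values occur only at a small set of times. To avoid a loss, the two ranges must meet with no gap.

Fix an even $\varphi\in C_c^\infty((-2,2))$ with $0\leq\varphi\leq1$ and $\varphi=1$ on $[-1,1]$, and put
\[
 w_N(t)=\sup\nolimits_{y\in\RR}\Big|\sum\nolimits_{l\in\ZZ}\varphi(l/N)e(l^2t+ly)\Big|^2 .
\]
The following lemma is a form of the large values inequality of Bourgain \cite{B89,B93}. We prove it in the appendix.

\begin{lemma}\label{lem:large}
There is a constant $C_0\geq1$ such that for all positive integers $N$ and $\Lambda$, all $Q\in[1,N]$, and all measurable $E\subset\TT$,
\[
 \int_E\int_Ew_N(\Lambda(t-t'))\,dt\,dt'\leq C_0|E|\Big(\frac{N^2|E|}Q+(QN^2|E|)^{1/24}\Big).
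\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:trace}]
Normalize $\|c\|_2=1$. Write $I_i=\{r_i+q_il:0\leq l<n_i\}$ with $q_i\geq1$, and put $\beta=n_1n_2/N^2\in[N^{-2},1]$. Let $\mathcal J_n(E)$ be the supremum over $\Lambda$ of the left side in Lemma \ref{lem:large}, with $n$ in place of $N$. We first record a consequence of that lemma:
\begin{equation}\label{consequence}
 2C_0N\leq\alpha^2\leq N^2\ \text{ and }\ \alpha^2|E|^2\leq\mathcal J_N(E)\quad\Longrightarrow\quad N^2|E|\lesssim(N/\alpha)^{5/2}.
\end{equation}
Indeed, take $Q=2C_0N^2/\alpha^2\in[1,N]$ and absorb the first term. This gives $N^2|E|\leq Q(QN^2|E|)^{1/24}$, so $N^2|E|\leq Q^{25/23}\leq Q^{5/4}$.

\medskip\noindent\emph{Step 1: mass on a set of times.} Consider $v(t)=\sum_{k\in I_1}b_k\,e(Ak(k+1)t)$ with $\|b\|_2=1$, so that $\|v\|_2=1$ and $|v|^2\leq N$. Let $E=\{|v|>\alpha\}$, and choose a unimodular function $\zeta$ with $\zeta v=|v|$. By Cauchy--Schwarz, with $k=r_1+q_1l$,
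\[
 \alpha^2|E|^2\leq\sum_{l\in\ZZ}\varphi(l/N)\Big|\int_E\zeta(t)e(Ak(k+1)t)\,dt\Big|^2\leq\int_E\int_Ew_N(Aq_1^2(t-t'))^{1/2}\,dt\,dt'.
\]
Hence $\alpha^4|E|^2\leq\mathcal J_N(E)$. If $2C_0N\leq\alpha^4\leq N^2$, then \eqref{consequence}, with $\alpha^2$ in place of $\alpha$, gives $\alpha^6|E|\lesssim N^{1/2}\alpha$. Summing over dyadic $\alpha\leq N^{1/2}$, and using $\|v\|_2=1$ on the set where $|v|^4\lesssim N$, we obtain $\|v\|_6^6\lesssim N$.

We apply this for each fixed $m$. By Parseval's identity in $y$ and Minkowski's inequality, $\|F_c\|_{L^6_tL^2_y}\lesssim N^{1/6}$. Thus, for every measurable $E\subset\TT$,
\begin{equation}\label{mass}
 \int_E\int_\TT|F_c|^2\,dy\,dt\lesssim N^{1/3}|E|^{2/3}.
\end{equation}

\medskip\noindent\emph{Step 2: times at which $F_c$ is large.} Let $E_\alpha=\{t:\sup_y|F_c(t,y)|>\alpha\}$. This set is empty for $\alpha\geq\beta^{1/2}N$. Choose a measurable function $y(t)$ with $|F_c(t,y(t))|>\alpha$ on $E_\alpha$, and repeat the computation of Step 1 for $F_c(t,y(t))$. For any integers $n_i'\geq n_i$, the weight $\varphi(l_1/n_1')\varphi(l_2/n_2')$ gives
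\[
 \alpha^2|E_\alpha|^2\leq\int_{E_\alpha}\int_{E_\alpha}w_{n_1'}(Aq_1^2(t-t'))^{1/2}\,w_{n_2'}(Bq_2^2(t-t'))^{1/2}\,dt\,dt'.
\]
By Cauchy--Schwarz,
\begin{equation}\label{gram}
 \alpha^4|E_\alpha|^4\leq\mathcal J_{n_1'}(E_\alpha)\,\mathcal J_{n_2'}(E_\alpha).
\end{equation}
Taking $n_1'=n_2'=N$ and using \eqref{consequence}, we find
\begin{equation}\label{high}
 |E_\alpha|\lesssim N^{-2}(N/\alpha)^{5/2}\qquad\text{if }\alpha^2\geq2C_0N .
\end{equation}
Next take $n_i'=n_i$ in \eqref{gram}, and apply Lemma \ref{lem:large} with $Q=n_i$. This gives
\[
 \alpha^4|E_\alpha|^2\leq C_0^2\big(n_1|E_\alpha|+N^{1/8}\big)\big(n_2|E_\alpha|+N^{1/8}\big).
\]
If $\alpha^2\geq2C_0\beta^{1/2}N$, the term $C_0^2n_1n_2|E_\alpha|^2$ can be absorbed, leaving $\alpha^4|E_\alpha|^2\lesssim N^{9/8}|E_\alpha|+N^{1/4}$. Therefore
\begin{equation}\label{middle}
 |E_\alpha|\lesssim N^{9/8}\alpha^{-4}\qquad\text{if }2C_0\beta^{1/2}N\leq\alpha^2<2C_0N .
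\end{equation}

\medskip\noindent\emph{Step 3: summation.} Let $\alpha_0^2=\max(2C_0\beta^{1/2}N,N^{1/2})\lesssim N\beta^{1/4}$. By \eqref{mass},
\[
 \|F_c\|_4^4\lesssim\alpha_0^2+\sum\nolimits_{\alpha=2^i\alpha_0,\ i\geq0}\alpha^2N^{1/3}|E_\alpha|^{2/3}.
\]
By \eqref{middle}, a term with $\alpha^2<2C_0N$ is $O(N^{13/12}\alpha^{-2/3})$. Since $\alpha_0\geq N^{1/4}$, these terms sum to $O(N^{11/12})=O(N\beta^{1/24})$. By \eqref{high}, each remaining term is $O(N(\alpha/N)^{1/3})$. It vanishes unless $\alpha<\beta^{1/2}N$, so these terms sum to $O(N\beta^{1/6})$.
\end{proof}

\section{Analysis of Shorter Windows via Residue Classes}\label{sec:windows}

In this section we prove Proposition \ref{prop:window}. We assume the integral case throughout. For dyadic $R\geq1$, let $\Sigma_R=\{(h,j,n):R/2<|(h,j)|\leq R\}$. The main step is the following bound.

\begin{lemma}\label{lem:shell}
Suppose $c\geq0$ is supported in a square of side $2R$, and $\|c\|_2\leq1$. Then for all dyadic $M$,
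\[
 [\Gamma_c\one_{\Sigma_R}]_M^2\lesssim M^{3/4}R^{1/4}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:window}]
By \eqref{localize} and Lemma \ref{lem:shell}, we have $[\Gamma_c\one_{\Sigma_R}]_M\lesssim M^{3/8}R^{1/8}\|c\|_2^2$ with no assumption on the support of $c$. The part of $\Gamma_c$ with $(h,j)=(0,0)$ contributes $\|c\|_2^2$. Sum over $R\leq N$.
\end{proof}

A direct count of the pairs $(a,a')$ belonging to a given window and given $(j,n)$ has size about $M\tau(\gcd(j,n))$. The next lemma does better by first separating the residue classes of $a$.

\begin{lemma}\label{lem:count}
Let $c$ be as in Lemma \ref{lem:shell}, and let $d$ be a positive integer with $d^2\leq M$. Let $\Gamma_{c,d}$ be the restriction of $\Gamma_c$ to the points of $\Sigma_R$ with $\gcd(h,j)=d$. Then
\[
 [\Gamma_{c,d}]_M^2\lesssim\frac M{d^2}\sum\nolimits_ac_a^2\gcd(2k_a+1,d).
\]
\end{lemma}

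\begin{proof}
If a pair $(a,a')$ contributes to $\Gamma_{c,d}$, then $a$ and $a'$ lie in the same class $r=(r_1,r_2)\in(\ZZ/d\ZZ)^2$. Write $\Gamma_{c,d}=\sum_r\Gamma_{c,d,r}$ accordingly, and put
\[
 \mu_r=\sum\nolimits_{a\equiv r}c_a^2,\qquad\gamma_r=\gcd(2r_1+1,d).
\]
Fix $r$, a window $J$ of length $M$, and $(j,n)$. We count the pairs $(a,a')$ occurring in $\sum_{h\in J}\Gamma_{c,d,r}(h,j,n)$. Dividing \eqref{nformula} by $d$ gives
\[
 n/d\equiv A(2r_1+1)(h/d)+2Br_2(j/d)\pmod d .
\]
So $h/d$ lies in a single class modulo $d/\gcd(A(2r_1+1),d)$, and this modulus is at least $d/(A\gamma_r)$. The number of possible $h\in J$ is thus at most $AM\gamma_rd^{-2}+1\lesssim M\gamma_rd^{-2}$.

Now fix $h$ as well, so that $a$ is determined by $a'$. By \eqref{nformula}, two possible values of $a'$ differ by a vector $d(x,y)$, where $x$ and $y$ are integers with $Ahx+Bjy=0$. Then $(x,y)$ is an integer multiple of $(Bj,-Ah)/\gcd(Ah,Bj)$, and $\gcd(Ah,Bj)\leq ABd$. Distinct values of $a'$ are therefore at distance at least $|(h,j)|/(AB)\gtrsim R$ from each other. They lie in a square of side $2R$, so there are $O(1)$ of them.

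In total there are $O(M\gamma_rd^{-2})$ pairs, and Cauchy--Schwarz gives $[\Gamma_{c,d,r}]_M^2\lesssim M\gamma_rd^{-2}\mu_r^2$. By the triangle inequality, and since $\sum_r\mu_r\leq1$,
\[
 [\Gamma_{c,d}]_M^2\lesssim\frac M{d^2}\Big(\sum\nolimits_r\gamma_r^{1/2}\mu_r\Big)^2\leq\frac M{d^2}\sum\nolimits_r\gamma_r\mu_r.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:shell}]
If $M\geq R$, then \eqref{parseval} and Proposition \ref{prop:trace} give $[\Gamma_c]_M^2\lesssim R$, which suffices. If $M\leq R^{23/24}$, then \eqref{trivial} and Lemma \ref{lem:lossy} give $[\Gamma_c]_M^2\lesssim MR^{1/96}\leq M(R/M)^{1/4}$. So assume that $R^{23/24}<M<R$. Put
\[
 \eta=\frac1{100},\qquad Z=R^{1/6},\qquad\Theta=(R/M)^{1/8},
\]
so that $M\Theta^2=R\Theta^{-6}=M^{3/4}R^{1/4}$. We use two divisor sums,
\[
 \sigma_1(k)=\sum_{\substack{\gamma\mid2k+1\\ \gamma\leq Z}}\gamma^{\eta-1},\qquad\sigma_2(j,n)=\sum_{d\mid\gcd(j,n)}d^{-\eta}\quad(j\neq0).
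\]
Let $c'$ be the restriction of $c$ to the points with $\sigma_1(k)\leq\Theta$, and let $c''=c-c'$. On $\Sigma_R$, the function $\Gamma_c$ is at most the sum of the five non-negative functions
\begin{gather*}
 \Gamma^{(1)}=\Gamma_c\one_{\{j=0\}},\qquad\Gamma^{(2)}=\Gamma_c\one_{\{0<|j|\leq R,\ \gcd(h,j)>Z\}},\qquad\Gamma^{(3)}=\Gamma_c-\Gamma_{c'},\\
 \Gamma^{(4)}=\Gamma_c\one_{\{0<|j|\leq R,\ \sigma_2>\Theta\}},\qquad\Gamma^{(5)}=\one_{\{j\neq0,\ \sigma_2\leq\Theta\}}\sum\nolimits_{d\leq Z}\Gamma_{c',d}.
\end{gather*}
We bound them in turn.

\medskip\noindent\emph{The terms with $j=0$.} The function $\Gamma^{(1)}$ is the sum over $m_0$ of the functions \eqref{defGamma} associated with $c\one_{\{m=m_0\}}$. By \eqref{parseval} and Proposition \ref{prop:trace} with $\#I_2=1$, we obtain $[\Gamma^{(1)}]_\infty^2\lesssim R^{23/24}\leq M$.

\medskip\noindent\emph{Large common divisors.} Fix $0<|j|\leq R$. A window of length $M$ contains at most $\tau(|j|)(M/Z+1)\lesssim_\varepsilon R^\varepsilon M/Z$ integers $h$ with $\gcd(h,j)>Z$. By Cauchy--Schwarz and Lemma \ref{lem:lossy},
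\[
 [\Gamma^{(2)}]_M^2\lesssim_\varepsilon R^\varepsilon(M/Z)\,[\Gamma_c]_1^2\lesssim M .
\]

\medskip\noindent\emph{Degrees at which $\sigma_1$ is large.} Expand $\sigma_1(k)^6$, and group the terms by the least common multiple $q\leq Z^6=R$ of the six divisors. This gives
\[
 \sigma_1(k)^6\leq\sum\nolimits_{q\leq R,\ q\mid2k+1}\tau(q)^6q^{\eta-1}.
\]
For $q\leq R$, let $\mathcal S_q$ be the set of points of $\Ind$ in our square with $q\mid2k+1$. It is a product of two progressions, with $O(R/q)$ and $O(R)$ terms. Let $\|G\|_{L^{4/3}(\TT^2)}=1$, and write $G_a=\widehat G(\lambda_a,m_a)$. The dual form of Proposition \ref{prop:trace} is
\[
 \sum\nolimits_{a\in\mathcal S_q}|G_a|^2\lesssim R^{1/2}q^{-1/48}.
\]
Since $\eta<1/48$, it follows that
\[
 |\langle F_{c''},G\rangle|^2\leq\sum_{a\in\operatorname{supp}c''}|G_a|^2\leq\Theta^{-6}\sum_{q\leq R}\tau(q)^6q^{\eta-1}\sum_{a\in\mathcal S_q}|G_a|^2\lesssim R^{1/2}\Theta^{-6}.
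\]
Thus $\|F_{c''}\|_4^2\lesssim R^{1/2}\Theta^{-6}$. By Parseval's identity and Proposition \ref{prop:trace},
\[
 [\Gamma^{(3)}]_\infty^2=\big\||F_c|^2-|F_{c'}|^2\big\|_2^2\leq\|F_{c''}\|_4^2\big(\|F_c\|_4+\|F_{c'}\|_4\big)^2\lesssim R\Theta^{-6}.
\]

\medskip\noindent\emph{Frequencies at which $\sigma_2$ is large.} For an absolute constant $C$, with $p$ running over primes,
\[
 \sigma_2(j,n)^6\leq\prod_{p\mid\gcd(j,n)}(1-p^{-\eta})^{-6}\leq\sum_{\substack{q\mid\gcd(j,n)\\ q\text{ squarefree}}}C^{\omega(q)}q^{-\eta}.
\]
Fix a squarefree $q\leq R$, and partition the points of $\Ind$ in our square into classes $\mathcal E$ according to the value of $(Ak(k+1),m)$ modulo $q$. If a pair $(a,a')$ has $q\mid j$ and $q\mid n$, then $a$ and $a'$ are in the same class. Hence
\[
 \Gamma_c\one_{\{q\mid j,\ q\mid n\}}\leq\sum\nolimits_{\mathcal E}\Gamma_{c\one_{\mathcal E}}.
\]
Modulo a prime $p\nmid A$, the polynomial $Ak(k+1)$ takes each value at most twice. So each $\mathcal E$ is a disjoint union of at most $A2^{\omega(q)}$ products of two progressions with $O(R/q)$ terms. By Proposition \ref{prop:trace}, the triangle inequality and Cauchy--Schwarz,
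\[
 [\Gamma_{c\one_{\mathcal E}}]_\infty=\|F_{c\one_{\mathcal E}}\|_4^2\lesssim2^{\omega(q)}(R/q)^{1/2}\|c\one_{\mathcal E}\|_2^2 .
\]
Summing over $\mathcal E$ gives $[\Gamma_c\one_{\{q\mid j,\,q\mid n\}}]_\infty^2\lesssim4^{\omega(q)}R/q$. Only $q\leq R$ can divide a non-zero $j$ with $|j|\leq R$, so
\[
 [\Gamma^{(4)}]_\infty^2\lesssim R\Theta^{-6}\sum\nolimits_q(4C)^{\omega(q)}q^{-1-\eta}\lesssim R\Theta^{-6}.
\]

\medskip\noindent\emph{The main term.} By \eqref{nformula}, $\Gamma_{c',d}(h,j,n)$ vanishes unless $d$ divides both $j$ and $n$. For $j\neq0$ and any window $J$, Cauchy--Schwarz therefore gives
\[
 \Big(\sum_{d\leq Z}\sum_{h\in J}\Gamma_{c',d}(h,j,n)\Big)^2\leq\sigma_2(j,n)\sum_{d\leq Z}d^\eta\Big(\sum_{h\in J}\Gamma_{c',d}(h,j,n)\Big)^2 .
\]
Since $Z^2\leq M$, Lemma \ref{lem:count} applies, and
\[
 [\Gamma^{(5)}]_M^2\lesssim M\Theta\sum\nolimits_a(c'_a)^2\sum\nolimits_{d\leq Z}d^{\eta-2}\gcd(2k_a+1,d).
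\]
Group the inner sum by $\gamma=\gcd(2k_a+1,d)$. It is at most
\[
 \sum_{\gamma\mid2k_a+1,\ \gamma\leq Z}\gamma\sum_{l\geq1}(\gamma l)^{\eta-2}\lesssim\sigma_1(k_a),
\]
and $\sigma_1(k_a)\leq\Theta$ on the support of $c'$. Thus $[\Gamma^{(5)}]_M^2\lesssim M\Theta^2$. Adding the five bounds, and using \eqref{trivial}, completes the proof.
\end{proof}

Propositions \ref{prop:transfer}, \ref{prop:trace} and \ref{prop:window} are now established, and with them Theorem \ref{thm:bil}.

\section{Appendix}

It remains to prove Lemma \ref{lem:large} and Proposition \ref{prop:fixed}. Both proofs follow established arguments.

\begin{proof}[Proof of Lemma \ref{lem:large}]
We use the Weyl sum estimate of \cite[Lemma 3.18]{B93}; see also \cite{KV}. It states that if $1\leq q\leq N$, $\gcd(p,q)=1$ and $|t-p/q|\leq1/(qN)$, then
\[
 w_N(t)\lesssim\frac{N^2}{q(1+N^2|t-p/q|)}.
\]
By Dirichlet's theorem, every $t$ has such an approximation. Either the denominator is at least $Q$, or $q\leq Q$ and $|t-p/q|\leq Q/(qN^2)$. Hence $w_N\lesssim N^2/Q+\Psi$, where
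\[
 \Psi(t)=\sum_{q\leq Q}\frac1q\sum_{p\in\ZZ}\psi_q(t-p/q),\qquad\psi_q(t)=\frac{N^2}{1+N^2|t|}\one_{\{|t|\leq Q/(qN^2)\}}.
\]
The Fourier coefficients of $\Psi$ are $\widehat\Psi(n)=\sum_{q\leq Q,\,q\mid n}\widehat\psi_q(n)$. The function $\psi_q$ has integral $2\log(1+Q/q)$ and total variation $2N^2$. So $\widehat\Psi(0)\lesssim Q\leq N^2/Q$, and for $n\neq0$,
\[
 |\widehat\Psi(n)|\lesssim\tau_Q(n)\log(2Q)\min(1,N^2/|n|),
\]
where $\tau_Q(n)$ is the number of divisors of $n$ in $[1,Q]$. For all $Y\geq1$,
\[
 \sum_{1\leq n\leq Y}\tau_Q(n)^{24}\leq\sum_{q_1,\dots,q_{24}\leq Q}\frac Y{\operatorname{lcm}(q_1,\dots,q_{24})}\leq Y\sum_{l\leq Q^{24}}\frac{\tau(l)^{24}}l\lesssim YQ^{1/2}.
\]
Summing over dyadic ranges of $n$ gives $\sum_{n\neq0}|\widehat\Psi(n)|^{24}\lesssim N^2Q$. The Fourier coefficients of $\one_E$ are bounded by $|E|$, and their squares sum to $|E|$. By H\"older's inequality,
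\[
 \int_E\int_E\Psi(\Lambda(t-t'))\,dt\,dt'=\sum_n\widehat\Psi(n)|\widehat{\one_E}(\Lambda n)|^2\lesssim\frac{N^2}Q|E|^2+(N^2Q)^{1/24}|E|^{25/24}.\qedhere
\]
\end{proof}

We now define the function spaces. For $0<T\leq1$ and a right-continuous $u:[0,T]\to L^2(X)$, put
\[
 \|u\|_V^2=\|u(0)\|_2^2+\sup\sum\nolimits_l\|e^{-it_l\Delta}u(t_l)-e^{-it_{l-1}\Delta}u(t_{l-1})\|_2^2,
\]
with the supremum over partitions of $[0,T]$. The space $Y^s_T$ consists of all $u\in C([0,T];H^s)$ such that
\[
 \|u\|_{Y^s}^2=\sum\nolimits_NN^{2s}\|P_Nu\|_V^2<\infty .
\]
We have $\sup_t\|u(t)\|_{H^s}\lesssim\|u\|_{Y^s}$ and $\|e^{it\Delta}\phi\|_{Y^s}=\|\phi\|_{H^s}$. A \emph{$U^p$ atom} is a function $\sum_l\one_{I_l}(t)e^{it\Delta}\phi_l$, where the $I_l$ are finitely many disjoint intervals of the form $[t',t'')$ and $\sum_l\|\phi_l\|_2^p\leq1$. Let $U^p$ be the corresponding atomic space. The norms of $V$ and $U^4$ are bounded by a constant times the norm of $U^2$. We use the following result of Hadac, Herr and Koch \cite[Proposition 2.5]{HHK}: if $\|u\|_V\leq1$ and $\ell\geq1$, then on $[0,T)$,
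\begin{equation}\label{HHKdecomp}
 u=u'+u'',\qquad\|u'\|_{U^2}\lesssim\ell,\qquad\|u''\|_{U^4}\lesssim e^{-\ell}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:fixed}]
We may assume $\delta\leq1$. All constants below are independent of $T$.

\medskip\noindent\emph{Step 1: the bilinear estimate in $V$.} Let $u=P_{N_1}u$ and $v=P_{N_2}v$, where $N_1\geq N_2$, and put $\kappa=N_2/N_1+1/N_2$. Applying the hypothesis to atoms gives
\[
 \|uv\|_{L^2}\lesssim N_2^\sigma\kappa^\delta\|u\|_{U^2}\|v\|_{U^2},\qquad\|u\|_{L^4}\lesssim N_1^{\sigma/2}\|u\|_{U^4}.
\]
The second bound and Bernstein's inequality give
\[
 \|uv\|_{L^2}\lesssim\min\big((N_1N_2)^{\sigma/2},N_2^{3/2}\big)\|u\|_{U^4}\|v\|_{U^4}\lesssim N_2^\sigma\kappa^{-1}\|u\|_{U^4}\|v\|_{U^4}.
\]
Apply \eqref{HHKdecomp} to both factors with $\ell=2\log(4/\kappa)$, and project the pieces by $P_{N_1}$ and $P_{N_2}$. We obtain
\begin{equation}\label{bilV}
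 \|uv\|_{L^2([0,T]\times X)}\lesssim N_2^\sigma\kappa^{\delta/2}\|u\|_V\|v\|_V .
\end{equation}
By Cauchy--Schwarz, it follows that for $u=P_Nu$ and any $w\in Y^\sigma_T$,
\begin{equation}\label{bilsum}
 \sum\nolimits_{N'\leq4N}\|u\,P_{N'}w\|_{L^2}\lesssim\|u\|_V\|w\|_{Y^\sigma}.
\end{equation}

\medskip\noindent\emph{Step 2: the trilinear estimate.} Let
\[
 \mathcal I(u_1,u_2,u_3)(t)=\int_0^te^{i(t-t')\Delta}(u_1\overline{u_2}u_3)(t')\,dt'.
\]
Each $P_N\mathcal I$ is well defined and continuous in $t$, because $H^{1/2}(X)\subset L^3(X)$. We claim that for $s\geq\sigma$,
\begin{equation}\label{tri}
 \|\mathcal I(u_1,u_2,u_3)\|_{Y^s}\lesssim\sum\nolimits_i\|u_i\|_{Y^s}\prod\nolimits_{l\neq i}\|u_l\|_{Y^\sigma}.
\end{equation}
By duality in $\ell^2$, the norm $\|P_{N_0}\mathcal I\|_V$ is the supremum of $|\int_0^T\int_Xu_1\overline{u_2}u_3\overline v|$ over $U^2$ atoms $v=P_{N_0}v$. Decompose each $u_i$ into its pieces $P_{N_i}u_i$. Conjugations play no role in the estimates, so we consider only the terms with $N_1\geq N_2\geq N_3$. An integral of four eigenfunctions vanishes unless each $|a|$ is at most the sum of the other three. Thus we may assume that $N_0\leq4N_1$ and $N_1\leq4\max(N_0,N_2)$. We bound each term by
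\[
 \|P_{N_1}u_1\,P_{N_3}u_3\|_{L^2}\,\|v\,P_{N_2}u_2\|_{L^2}.
\]
By \eqref{bilsum}, the sum of the first factor over $N_3$ is $O(\|P_{N_1}u_1\|_V\|u_3\|_{Y^\sigma})$. The sum of the second factor over $N_2$ is $O(\|u_2\|_{Y^\sigma})$. This follows from \eqref{bilsum} if $N_1\leq4N_0$. Otherwise $N_1/4\leq N_2\leq N_1$, and it follows from \eqref{bilV}. The total is
\[
 \lesssim\|u_2\|_{Y^\sigma}\|u_3\|_{Y^\sigma}\sum\nolimits_{N_1\geq N_0/4}\|P_{N_1}u_1\|_V .
\]
Multiplying by $N_0^s$ and applying Schur's test gives \eqref{tri}. It also follows that $\mathcal I\in C([0,T];H^s)$.

\medskip\noindent\emph{Step 3: the fixed point.} For $0<\vartheta\leq1$, put $\|u\|_*=\|u\|_{Y^\sigma}+\vartheta\|u\|_{Y^s}$ and $\|\phi\|_*=\|e^{it\Delta}\phi\|_*$. By \eqref{tri}, we have $\|\mathcal I(u_1,u_2,u_3)\|_*\leq C\prod_i\|u_i\|_*$, with $C$ independent of $\vartheta$. Suppose two of the factors take values in the range of $P_{\leq K}$, which is a finite dimensional space of smooth functions. Then the bound $\|\mathcal I\|_{Y^s}\leq\|u_1\overline{u_2}u_3\|_{L^1_tH^s}$ allows us to replace $C$ by $C_KT$.

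Given $E\geq1$ and $0<\epsilon\leq1$, call $u$ \emph{admissible} if
\[
 u=u^\flat+u^\sharp,\qquad u^\flat=P_{\leq K}u^\flat,\qquad\|u^\flat\|_*\leq E,\qquad\|u^\sharp\|_*\leq2\epsilon .
\]
Choose $\epsilon$ small in terms of $E$, and then $T$ small in terms of $E$ and $K$. For admissible $u$ and $\tilde u$, and any $w$, we then have
\begin{align}
 \|\mathcal I(u,u,u)\|_*&\leq20CE\epsilon^2+7C_KTE^3\leq\epsilon,\label{self}\\
 \|\mathcal I(w,u,\tilde u)\|_*&\leq(8CE\epsilon+C_KTE^2)\|w\|_*\leq\tfrac16\|w\|_*,\label{contract}
\end{align}
with the arguments in \eqref{contract} taken in any order. Let
\[
 \mathcal U=\{\phi\in H^s:\|\phi\|_*<E,\ \|P_{>K}\phi\|_*<\epsilon\}.
\]
For $\phi\in\mathcal U$, all $u$ with $\|u-e^{it\Delta}\phi\|_*\leq\epsilon$ are admissible. By \eqref{self} and \eqref{contract}, the map $u\mapsto e^{it\Delta}\phi\mp i\mathcal I(u,u,u)$ is a contraction of this ball. Its fixed point solves \eqref{NLS}. The estimate \eqref{contract} also gives Lipschitz dependence on $\phi\in\mathcal U$, and smooth dependence follows from the implicit function theorem.

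Every element of $H^s$ lies in such a set $\mathcal U$, with $\vartheta=1$ and with $E$ and $K$ large. If $s>\sigma$, then $\|P_{>K}\phi\|_*\leq(K^{\sigma-s}+\vartheta)\|\phi\|_{H^s}$, so $\mathcal U$ contains any given ball for suitable $E$, $K$ and $\vartheta$.

Finally, consider two solutions in $Y^s_T$ with the same initial value. For large $E$ and $K$, both are admissible on every subinterval of $[0,T]$, because the series defining their norms converge. By \eqref{contract}, they agree on successive subintervals of a fixed small length, and hence on $[0,T]$.
\end{proof}

\end{document}
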